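\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title{Zeros of Pairs of Quadratic Forms in Seven Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Manin--Peyre conjecture for every nonsingular intersection of two quadrics in $\mathbb P^6$ that contains a quadric surface defined over $\Q$. The number of variables lies beyond the square-root barrier of the circle method. The proof combines a sieve bound with the low entropy method for torus orbits on $\mathrm{Sp}_4$.
\end{abstract}

\section{Introduction}
Let $F_1,F_2\in\Z[X_1,\ldots,X_7]$ be quadratic forms that define a nonsingular complete intersection $X\subset\mathbb P^6$. Our subject is the number of integral solutions of
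\begin{align}\label{goal}
F_1(x)=F_2(x)=0
\end{align}
of bounded size. Over $\overline\Q$ there are $64$ planes on $X$, and a rational plane carries as many points as are expected on all of $X$. We therefore write $X^\circ$ for the complement of the planes, and $\mathcal N(B)$ for the number of primitive $x\in\Z^7$ with $|x|\le B$ that represent a point of $X^\circ$.

\begin{thm}\label{main}
Suppose that $X$ contains a quadric surface defined over $\Q$. Then
$$\mathcal N(B)=B^3\bigl(\mathcal J\mathfrak S+o(1)\bigr),$$
where $\mathcal J$ is the singular integral and $\mathfrak S$ is the product of the $p$-adic densities of primitive solutions of \eqref{goal}. If $X$ has points over $\R$ and every $\Q_p$, then $\mathcal J\mathfrak S>0$, and the points counted equidistribute in $X(\mathbb A_\Q)$ for the Tamagawa measure.
\end{thm}

This is the conjecture of Manin and Peyre \cite{FMT,Pe} for $X$. The hypothesis is purely arithmetic, since over $\overline\Q$ every such $X$ contains quadric surfaces. It holds, for example, for
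$$x_1^2+x_2^2+x_3^2=x_4^2+x_5^2+x_6^2,\qquad a_1x_1^2+\cdots+a_7x_7^2=0$$
whenever $a_7\ne0$ and $a_1,a_2,a_3,-a_4,-a_5,-a_6$ are distinct.

For a nonsingular pair of quadratic forms in $n$ variables the conjecture predicts an asymptotic formula of order $B^{n-4}$ as soon as $n\ge6$. Birch \cite{Bi} obtained it for $n\ge14$ and Munshi \cite{Mu} for $n\ge11$. Li, Rydin Myerson and Vishe \cite{LRV} reached $n\ge10$, and $n=9$ under the generalised Lindel\"of hypothesis. Nine variables were known to suffice for diagonal forms by Cook \cite{Co} and over $\mathbb F_q(t)$ by Vishe \cite{Vi}. For general systems at this threshold see the recent work of Kim and Yeon \cite{KY}. Square-root cancellation in the generating exponential sum leaves an error of size $B^{n/2}$, which for $n=7$ exceeds the main term by a factor $B^{1/2}$. We know of no earlier asymptotic formula for a nonsingular pair in seven variables.

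We start in section \ref{prep} by writing $X$ as a double cover of the Grassmannian of planes in $\Q^4$. A point of height $B$ gives a plane lattice of determinant about $B$. As in Schmidt's count of subspaces \cite{Sc}, we sort the points by a vector $v$ of length about $B^{1/2}$ in this lattice. This produces about $B^2$ quadric surfaces $Y_v\subset X$. Each has discriminant about $B^2$ and should contain about $B$ of our points.

In section \ref{upper} we prove upper bounds of the correct order by cutting the $Y_v$ into conics. This is close to the approach of Browning and Heath-Brown \cite{BH} to quadric surfaces. The sieve argument is that of Erd\H os \cite{Er} and Nair and Tenenbaum \cite{NT}.

In section \ref{torus} we turn the upper bound into an asymptotic formula. The number of points on $Y_v$ is, up to a small error, the integral of a Siegel transform over a packet of orbits of a one-dimensional torus in $\mathrm{Sp}_4$. A second use of the sieve shows that limits of these packets have positive entropy and avoid all intermediate subgroups. The low entropy method of Lindenstrauss \cite{Li} and Einsiedler and Lindenstrauss \cite{EL1} then shows that they equidistribute. Deducing entropy from bounds for Siegel transforms is an idea of Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV1}, and excluding intermediate measures by a sieve is due to Khayutin \cite{Kh}. Related packets, for binary forms represented by quaternary ones, are studied by Kim, Wieser and Yang \cite{KWY}. The main terms are evaluated in section \ref{add}, and the proof is completed in section \ref{final}.

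\begin{rmk}
The use of measure rigidity means that we obtain no rate of convergence. The theorem also says nothing about those $X$ that contain no rational quadric surface, and for them the conjecture remains open.
\end{rmk}

\section{Preparation}\label{prep}
Throughout, $|\cdot|$ is the Euclidean norm, $\lambda_i$ denotes a successive minimum, $\tau$ is the divisor function and $l$ is a place of $\Q$. The letter $\delta$ denotes a small positive constant that may change from line to line. Implied constants may depend on the forms, on the weight $w$ below and on $\eps$.

\subsection{Normal Form}
Some member of the pencil of $F_1$ and $F_2$ vanishes on the $\mathbb P^3$ spanned by the given quadric surface. It is degenerate, so it has rank six because $X$ is nonsingular, and it is then a sum of three hyperbolic planes. Its vertex is not on $X$. Completing a square and rescaling, we bring \eqref{goal} over $\Q$ into the form
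\begin{align}\label{normal}
P(z)=0,\qquad F(x):=Q(z)-y^2=0,\qquad x=(z,y)\in\wedge^2\Z^4\oplus\Z .
\end{align}
Here $P(z)=z_{12}z_{34}-z_{13}z_{24}+z_{14}z_{23}$, and $Q$ has an integral symmetric matrix. A solution $x$ is primitive if and only if $z$ is, and $|x|\asymp|z|$.

Let $w_\infty\ge0$ be continuous with compact support in $\R^7\setminus0$. Let $w_p\ge0$ be locally constant, $\Z_p^\times$-invariant and supported on the primitive vectors of $\Z_p^7$, and let it be the indicator function of these for almost all $p$. Write $w(x/B)=w_\infty(x/B)\prod_pw_p(x)$, and let $\omega_l$ be the measure $dx/(dP\,dF)$ on the solutions of \eqref{normal} over $\Q_l$. We shall prove that
\begin{align}\label{weighted}
\Upsilon(B):=\sum_{[x]\in X^\circ}w(x/B)=B^3\Bigl(\prod_l\int w_l\,d\omega_l+o(1)\Bigr).
\end{align}
The product converges absolutely, as $\#X(\mathbb F_p)=p^4+p^3+O(p^2)$. The indicator function of the primitive vectors of any other lattice in $\Q^7$ is a finite sum of rational dilates of functions $\prod w_p$. Hence \eqref{weighted}, with the bound $O(B^3)$ of Proposition \ref{exc} for the points of small height, implies Theorem \ref{main}.

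\subsection{Quadric Surfaces}
For a primitive solution $x$ put $U_x=\{v\in\Z^4:v\wedge z=0\}$. This lattice and its orthogonal lattice $U_x^\perp$ have rank two and determinant $|z|$. For primitive $v\in\Z^4$ put
$$L_v=v\wedge\Z^4,\quad M_v=L_v\oplus\Z,\quad Q_v=Q|_{L_v},\quad \Delta(v)=-\det Q_v,\quad \chi_v(p)=\Bigl(\frac{\Delta(v)}p\Bigr).$$
The form $F|_{M_v}$ has determinant $\Delta(v)$ and defines a quadric surface $Y_v\subset X$. We have $x\in Y_v$ if and only if $v\in U_x$.

The dual of $L_v\cong\Z^4/\Z v$ is the lattice $v^\perp\subset\Z^4$, of determinant $|v|$. For $c\in v^\perp$ put $D(v,c)=-(\operatorname{adj}Q_v)(c)$, which is bihomogeneous of bidegree $(2,2)$. If $c$ is primitive, its kernel $\ell\subset L_v$ has determinant $|v||c|$, and $Q_\ell=Q|_\ell$ satisfies $\det Q_\ell=-D(v,c)$. For $x\in Y_v$ we have $z\in\ell$ if and only if $c\in U_x^\perp$.

The threefold $P=Q=0$ is a nonsingular quadratic line complex. We use the following classical facts, for which see \cite[Chapter 6]{GH} and \cite{Re}. The quartic surface $\Delta=0$ is geometrically integral with $16$ nodes. The rank of $Q_v$ is one at the nodes and at least two elsewhere, so the content of $Q_v$ is bounded. The scheme of lines on the complex is a smooth surface, which means that the three coefficients of $Q_\ell$ vanish transversally on the flag variety of pairs $(v,c)$.

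Let $\theta_0>0$ be a small constant, fixed in section \ref{excsec}. Let $v$ be primitive with $V/2<|v|\le V$, where $V$ is a power of two. We call $v$ \emph{regular} if the following hold.
\begin{itemize}
\item[(R1)] $\Delta(v)$ is not a square, and the primitive character $\chi$ of $\Q(\sqrt{\Delta(v)})$ satisfies
$$L(1,\chi)=\bigl(1+O(1/\log\log V)\bigr)\prod_{p\le(\log V)^{100}}(1-\chi(p)/p)^{-1}$$
with a suitable absolute implied constant.
\item[(R2)] $\lambda_3(v^\perp)\le V^{0.34}$. Then $\lambda_1(v^\perp)\gg V^{0.32}$ and $\lambda_1(L_v)\gg V^{0.66}$.
\item[(R3)] $p^2\nmid\Delta(v)$ for $V^{\theta_0}<p\le V^{0.99}$, and $Q_v$ has rank at least two modulo every $p>V^{0.99}$.
\end{itemize}
Given a large number $Z$, we call $v$ \emph{good} if it is regular and $p^2\nmid\Delta(v)$ for $Z<p\le V^{\theta_0}$. For good $v$ the form $Q_v$ has rank at least two modulo all $p>Z$. Moreover at most two primes $p>Z$ satisfy $p^2\mid\Delta(v)$ when $V$ is large, and they exceed $V^{0.99}$.

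\begin{lem}\label{reg}
Among the primitive $v$ with $|v|\le V$, there are $O(V^{4-\delta})$ that are irregular and $O(V^{2+\eps})$ with $\Delta(v)=0$.
\end{lem}
\begin{proof}
The second claim is the bound for integral surfaces in \cite[Theorem 9]{HB}. For the first we may assume $|v|\asymp V$. By \cite[Proposition 2.2]{GS} the approximation in (R1) holds for all but $O(V^{1/5})$ primitive characters of conductor at most $V^5$. So if (R1) fails, then $\Delta(v)$ is $d$ times a square for one of $O(V^{1/5})$ nonzero integers $d$. For each $d$ this excludes $(\frac12+o(1))p^4$ classes modulo every $p\nmid d$, and the large sieve leaves $O(V^{7/2}\log V)$ vectors.

If (R2) fails, then $v$ is orthogonal to a primitive $c$ with $|c|\ll V^{0.33}$. There are $\ll\sum_cV^3/|c|\ll V^{3.99}$ such $v$.

Let $p\le V$. There are $O(p)$ singular zeros of $\Delta$ modulo $p$. In the class $v_0+pv'$ of a nonsingular zero, $p^2\mid\Delta(v)$ is a nontrivial linear congruence for $v'$. Hence $p^2\mid\Delta(v)$ for $O(V^4/p^2+V^3)$ vectors, and we sum this over $V^{\theta_0}<p\le V^{0.99}$. The locus of rank at most one has codimension three, so the geometric sieve \cite[Theorem 3.3]{Bh} shows that the last condition of (R3) fails for $O(V^3)$ vectors.
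\end{proof}

\section{Upper Bounds}\label{upper}
\subsection{A Sieve Estimate}
Let $\mathcal Z$ be the smooth $\Z$-scheme of pairs $(v,c)$ with $v\ne0$ and $v\cdot c=0$, so that $v$ is primitive for its integral points. Let $\nu_l$ be the measure $dv\,dc/d(v\cdot c)$, rescaled at finite places so that $\mathcal Z(\Z_p)$ has mass one, and let $\nu=\prod_p\nu_p$. Fix $n\in\Z$ and a large constant $A$, and put
$$N=D(v,c)-n\Delta(v),\qquad r_p^+=\begin{cases}1&\text{if }p\nmid N,\\ A(1+\operatorname{ord}_pN)^2&\text{if }p\mid N.\end{cases}$$
Given $k\ge1$, put $r_p=1+\chi_v(p)$ if $p\,\|\,N$ and $p\nmid2k\Delta(v)$, and $r_p=r_p^+$ otherwise.

\begin{lem}\label{sieve}
There is a $\theta>0$ with the following property. Let $V\ll C\ll V^2$ and $k\le V^\theta$. Let $\Omega$ be a union of classes modulo $k$, and let $\Omega_\infty$ be a semialgebraic set of bounded complexity in a fixed compact subset of $\mathcal Z(\R)$. Then
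$$\sum_{\substack{(v,c)\in\mathcal Z(\Z)\cap\Omega,\ N\ne0\\(v/V,c/C)\in\Omega_\infty}}\ \prod_pr_p\ll V^3C^3\Bigl(\nu_\infty(\Omega_\infty)\int_\Omega\prod_{p\mid k}r_p^+\,d\nu+V^{-\theta}\Bigr).$$
\end{lem}
\begin{proof}
Cut $\Omega_\infty$ into small cubes and count $c$ in the lattice $v^\perp$ for the $v$ that satisfy (R2). This shows that the number of pairs in any union $\Omega'$ of classes modulo $d$ is
$$V^3C^3\bigl(\zeta(4)^{-1}\nu_\infty(\Omega_\infty)\nu(\Omega')+O(d^{20}V^{-\delta})\bigr).$$
Let $W$ be a sufficiently small power of $V$, and take $\theta$ so small that $k\le W$. All moduli below are at most a bounded power of $W$, so these error terms are acceptable.

Put $h(p^e)=\nu_p(p^e\mid N)$. Modulo $p$ the form $D(v,\cdot)$ is nondegenerate if $p\nmid2\Delta(v)$, and it is nonzero outside a set of $v$ of measure $O(p^{-3})$. Therefore
$$h(p)=p^{-1}+O(p^{-2}),\qquad\nu_p(p\mid N,\ p\mid\Delta)\ll p^{-2},\qquad h(p^e)\ll\min(p^{-2},p^{-\delta_1e})\quad(e\ge2).$$
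The last bound, with some fixed $\delta_1>0$, is the usual one for a nonzero polynomial. The first estimate also holds for each fixed $v$ with $p\nmid2\Delta(v)$, and the mean of $\chi_v(p)$ is $O(p^{-1/2})$ by Lang--Weil. So for $0\le\beta\le\delta_1/10$ we have
\begin{align}\label{local}
\sum_{e\ge1}p^{e\beta}\int_{p^e\|N}r_p\,d\nu_p=p^\beta\bigl(p^{-1}+O(p^{-3/2})\bigr)\qquad(p\nmid k).
\end{align}

Since $\prod r_p\ll V^\eps$, we may discard sets of density $O(V^{-\delta})$. We discard the pairs for which the part of $N$ composed of primes dividing $k$ exceeds $W$, and we sort the others by that part. For any fixed $\delta_2>0$ we may also discard those with $p^e\mid N$ for some $p\le W^{1/10}$, $e\ge2$ and $p^e>W^{\delta_2}$.

Write the part of $|N|$ coprime to $k$ as $ab$, where every prime factor of $a$ is smaller than every prime factor of $b$, and $a\le W$ is maximal. Define $j\ge0$ by requiring the least prime factor of $b$ to lie in $(W^{1/(j+1)},W^{1/j}]$, with $j=0$ if $b=1$. Then $\prod_{p\mid b}r_p\le A_1^{j+1}$ for a constant $A_1$. Put $A_2=2\log(2A_1)$.

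Suppose $j>10$, and put $y=W^{1/j}$ and $\beta=A_2/\log y$. If $\delta_2$ is small enough, the remaining pairs have $a>W^{1/2}$ and $\beta\le\delta_1/10$, since otherwise $N$ has one of the discarded prime power factors. We insert the factor $(a/W^{1/2})^\beta\ge1$. For each $a$ we apply an upper bound sieve with the primes $p\nmid ak$ that lie between a large constant and $y^{1/2}$. By \eqref{local} the contribution of $j$ is at most the asserted main term multiplied by
$$A_1^{j+1}e^{-A_2j/2}\prod_{\substack{p\le y^{1/2}\\p\nmid k}}\Bigl(1-\frac1p\Bigr)\prod_{\substack{p\le y\\p\nmid k}}\bigl(1+p^{\beta-1}+O(p^{-3/2})\bigr)\ll2^{-j}.$$
For $j\le10$ we argue in the same way with $\beta=0$ and $y=W$, sifting up to $W^{1/11}$.
\end{proof}

\subsection{Points on Conics}
In the rest of this section $n=0$. Let $v$ and $c\in v^\perp$ be primitive with $D=D(v,c)\ne0$, and put $H=|v||c|$. Let $m$ be the greatest common divisor of the entries of the matrix of $Q_\ell$, let $\gamma$ be the maximum of $|Q_\ell|$ on real unit vectors, and put $\kappa=(m/\gamma)^{1/2}$. Since $m^2\le|D|\le\gamma^2H^2$, we have $1\ll\kappa\le H^{1/2}$. Let $n_\ell$ be the number of primitive solutions $x$ with $z\in\ell$ and $|z|\asymp B$.

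\begin{lem}\label{conic}
We have $n_\ell\ll(1+\kappa B/H)\log(2+H^2/|D|)\prod_pr_p$.
\end{lem}
\begin{proof}
For two solutions consider the integer $b=Q(z,z')-yy'$, where $Q(\cdot,\cdot)$ is the bilinear form. At a place $l$ write $Q_\ell=aZ_1^2+a'Z_2^2$ with $|a|_l\ge|a'|_l$. We use an integral basis at odd primes, a basis of bounded index at $2$, and an orthonormal basis at $\infty$, where we also rescale the solutions to $|z|=1$. Then
\begin{align}\label{bid}
b\,\bigl(Q(z,z')+yy'\bigr)=-aa'(Z_1Z_2'-Z_2Z_1')^2 .
\end{align}
In particular $b=0$ forces $z'=\pm z$.

Let $l=p$ be odd, so that $|a'|_p=|D/m|_p$. Put all solutions with $|aZ_1^2|_p\le|a'|_p$ into one class. The others exist only if $a$ is a square, and satisfy $y/(\sqrt aZ_1)\equiv\pm1\pmod p$. We classify them by this sign and by $|Z_1|_p$. Two solutions in one class have $|b|_p\le|a'|_p$. This is clear for the first class. For the others it follows from \eqref{bid}, since $|Q(z,z')+yy'|_p=|aZ_1^2|_p$.

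There are at most $r_p^+$ classes. If $p\,\|\,D$, the first class is empty and there are at most $1+(a/p)$ others. If also $p\nmid\Delta(v)$, then $\Delta(v)$ is $a$ times a nonzero square modulo $p$. So there are always at most $r_p$ classes. At $p=2$ the same argument applies, with bounded factors in the threshold and the conclusions.

At $l=\infty$ we have $|a'|=|D|/(\gamma H^2)$. Let $0<t\le1$. We sort the solutions with $|aZ_1^2|\ge4|a'|$ by the signs of their coordinates and the dyadic size of $Z_1$, and we cut each arc into $O(1/t)$ equal parts. In each part \eqref{bid} gives $|b|\ll t^2|a'|$. The other solutions are $(Z_1,Z_2,y)=(|a'/a|^{1/2}u_1,u_2,|a'|^{1/2}u_3)$, with $u$ a bounded point on one of the cones $\pm u_1^2\pm u_2^2=u_3^2$. For these $|b|\ll|a'||u-u'|^2$, so $O(1/t)$ parts give the same bound. In all we have $O(t^{-1}\log(2+H^2/|D|))$ real classes.

Undoing the rescaling, two solutions that are in the same class at every place have $\prod_l|b|_l\ll(t\kappa B/H)^2$. If $t$ is a small multiple of $\min(1,H/\kappa B)$, the product formula gives $b=0$.
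\end{proof}

\begin{lem}\label{kappa}
Let $|v|\asymp V\ll C\ll B$, let $\Delta(v)\ne0$ and let $K\gg1$. Summing over primitive $c$ with $D\ne0$, we have
$$\sum_{|c|\asymp C,\ \kappa\ge K}\kappa\ll B^\eps\Bigl((VC)^{1/2}+\frac{C^2\lambda_3(v^\perp)}V+\frac{C^3}{KV}\Bigr).$$
Consequently $\sum_{|c|\asymp C}n_\ell\ll B^\eps(C^3/V+BC^2/V^2)$.
\end{lem}
\begin{proof}
As $m\mid\Delta(v)$, we may fix $m$ and the dyadic size of $\gamma$. If $c_0$ is one of the vectors counted, then $Q_v\equiv c_0c_0'\pmod m$ for a linear form $c_0'$, whose content has bounded greatest common divisor with $m$. Let $c$ be another and let $p^e\,\|\,m$. By Gauss's lemma one of $c_0,c_0'$ vanishes modulo $p^{\lceil e/2\rceil}$ on $\ker c$. So $c$ is proportional modulo some $m'\gg m^{1/2}$ to one of $O(\tau(m))$ primitive vectors. The same argument over $\R$ shows that $c$ makes an angle $O(\gamma^{1/2})$ with one of two lines.

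We thus count primitive vectors of a sublattice of index $m'^2$ in $v^\perp$, lying in a cylinder of length $O(C)$ and radius $O(\gamma^{1/2}C)$. Every plane sublattice has determinant $\gg m'V/\lambda_3(v^\perp)$. According as the vectors span a space of dimension one, two or three, their number is $O(1)$, $O(C^2\lambda_3(v^\perp)/\kappa V)$ or $O(C^3/\kappa^2V)$. This proves the first bound. The second follows from it, Lemma \ref{conic} and $\lambda_3(v^\perp)\ll V$.
\end{proof}

\subsection{Exceptional Points}\label{excsec}
Let $\mathcal X(B)$ be the set of primitive $x$ with $[x]\in X^\circ$ and $|x|\asymp B$. We call $x$ \emph{$\eta$-balanced} if $\lambda_1(U_x)$ and $\lambda_1(U_x^\perp)$ are both at least $\eta B^{1/2}$. Given $R\ge1$, $Z$ and $\vartheta>0$, we call a pair $(x,v)$ with $v\in U_x$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $v$ is good, and $x$ is a nonsingular point of $Y_v$ modulo every $p>Z$;
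\item[(A2)] $\chi_v(p)=1$ for at least two odd primes $p\le Z$;
\item[(A3)] $|\Delta(v)|_p\ge\vartheta$ for all $p\le Z$, $|\Delta(v)|\ge\vartheta B^2$ and $|v|\le(R-\vartheta)B^{1/2}$.
\end{itemize}

\begin{prop}\label{exc}
{\rm(a)} The number of $x\in\mathcal X(B)$ that are not $\eta$-balanced is $O(\eta^2B^3+B^{3-\delta})$. In particular, \eqref{normal} has $O(B^3)$ primitive solutions with $|x|\le B$.

{\rm(b)} Fix $\eta$ and $R$. Let $\mathcal E$ be the number of inadmissible pairs $(x,v)$ with $x\in\mathcal X(B)$ $\eta$-balanced, $v\in U_x$ primitive and $|v|\le RB^{1/2}$. Then
$$\lim_{Z\to\infty}\limsup_{\vartheta\to0}\limsup_{B\to\infty}B^{-3}\mathcal E=0.$$
\end{prop}
\begin{proof}
Let $c$ be a shortest vector of $U_x^\perp$. In (a) let $v$ be a shortest vector of $U_x$. The Hodge star exchanges the two lattices and replaces $Q$ by a form of the same kind, so there we may assume $|v|\le|c|$. In (b) both vectors have length $\asymp B^{1/2}$, with constants depending on $\eta$ and $R$. In both cases we work in dyadic ranges $|v|\asymp V$, $|c|\asymp C$ with $V\ll C\ll B^{1/2}$.

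\emph{Irregular $v$.} We use \cite[Theorem 1.11]{BG}. It states that a quadratic polynomial in $d\ge3$ variables, irreducible over $\Q$ and with quadratic part of rank at least two, has $O(B^{d-2+\eps})$ integral zeros of size at most $B$, uniformly in its coefficients. If $Q_v$ has rank one, then $Y_v$ is a union of planes. So every $Y_v$ contains $O(B^{2+\eps})$ points of $\mathcal X(B)$.

Suppose that $Q_v$ has rank at least two, and ignore the $O(1)$ points with $z\in\ker Q_v$. Then $D(v,\cdot)$ is not identically zero on $U_x^\perp$. Hence there is a primitive $c'\in U_x^\perp$ with $D(v,c')\ne0$ and $V\ll|c'|\ll\lambda_2(U_x^\perp)\ll B/V$. If $\Delta(v)\ne0$, Lemma \ref{kappa} bounds the number of $x$ by $B^{3+\eps}V^{-4}$. If $\Delta(v)=0$, Lemma \ref{conic} and $\kappa\ll B^{1/2}$ bound it by $B^{7/2+\eps}V^{-4}$. By Lemma \ref{reg} the irregular $v$ contribute
$$\ll B^\eps\bigl(V^{4-\delta}\min(B^2,B^3V^{-4})+V^2\min(B^2,B^{7/2}V^{-4})\bigr),$$
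which saves a power of $B$ over $B^3$.

\emph{Regular $v$.} If $D(v,c)=0$, then $Q_\ell$ is a multiple of the square of a linear form. As $\Delta(v)$ is not a square, $Y_v$ contains no rational line, so the multiplier is not a square and $\ell$ carries $O(1)$ points. Using a reduced basis of $v^\perp$ we see that there are $O(C^2V^{-0.66})$ such $c$. These terms contribute $O(B^{3-\delta})$.

Now let $D\ne0$. By Lemma \ref{kappa} the range $V\le B^{1/3}$ contributes $O(B^{8/3+\eps})$, so let $V>B^{1/3}$. Take $\theta$ from Lemma \ref{sieve} with $n=0$, and put $\theta_0=\theta/10$, which we may assume small. By (R2) and Lemma \ref{kappa}, the terms with $\kappa>V^{\theta_0}$ contribute $O(B^{3-\delta})$. We sort the others by $m\ll V^{2\theta_0}$ and by the dyadic sizes of $\gamma$ and $D$, and apply Lemmas \ref{conic} and \ref{sieve}. If $(v,c)$ is further restricted to sets $\Omega_\infty$ and $\Omega$ as in Lemma \ref{sieve}, with modulus $k\ll V^{2\theta_0}$, we obtain
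\begin{align}\label{master}
\sum n_\ell\ll BV^2C^2\Bigl(\int_{\Omega_\infty}R_\infty\,d\nu_\infty\int_\Omega\prod_{p\mid k}R_p\,d\nu+V^{-\theta/2}\Bigr).
\end{align}
Here $R_\infty=\gamma^{-1/2}\log(2+1/|D|)$, while $R_p=r_p^+\sum_{j\ge0,\,p^j\mid m}p^{j/2}$ for $c$ primitive at $p$ and $R_p=0$ otherwise. Indeed, by transversality the sets $\gamma\le t$ and $p^j\mid m$ have measures $O(t^3)$ and $O(p^{-3j})$, and all moments of $r_p^+$ are bounded. So in the sum over $m$ each prime $p\nmid k$ contributes a factor $1+O(p^{-2})$. For the same reasons $R_\infty$ and $R_p$ are integrable, and
\begin{align}\label{Rint}
\int R_p=1+O(p^{-1}),\qquad\int_{p^2\mid\Delta}R_p\ll p^{-3/2},\qquad\int_{\chi_v(p)\ne1}R_p\le\tfrac12+O(p^{-1/2}).
\end{align}

Summing \eqref{master} with $k=1$ over dyadic $V\ll\eta B^{1/2}$ and $C\ll B^{1/2}$ proves the first claim of (a). No point is $\eta$-balanced if $\eta$ is a large constant, and the planes contain $O(B^3)$ points. This gives the second.

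For (b), by \eqref{master} and \eqref{Rint} the regular $v$ that are not good contribute $O(Z^{-1/2}B^3+B^{3-\delta})$. Failure of (A2) contributes $B^3$ times a quantity that tends to zero as $Z\to\infty$. For fixed $Z$, failure of (A3) contributes $B^3$ times a quantity that tends to zero with $\vartheta$. Finally, suppose that $v$ is good and $x$ is singular modulo $p>Z$. Then $p^2\mid\Delta(v)$, so $p$ is one of at most two primes exceeding $V^{0.99}$. The vector $z$ spans the kernel of $Q_v$ modulo $p$, so $c$ satisfies a fixed nontrivial linear congruence modulo $p$. By (R2) there are $O(C^2V^{-0.66})$ such $c$. Since $\kappa\le V^{\theta_0}$, they contribute $O(B^{3-\delta})$.
\end{proof}

A plane lattice of determinant $d$ has $O(1+V^2/d)$ primitive vectors of length at most $V$. So part (a) gives, for $B'\ll B$,
\begin{align}\label{pairs}
\#\{(x,v)\text{ primitive}:\ x\in Y_v,\ |x|\asymp B',\ |v|\le RB^{1/2}\}\ll R^2BB'^2 .
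\end{align}

\section{Torus Orbits}\label{torus}
Fix $Z$, so large that $w_p$ is the standard weight for $p>Z$. Let $S=\{\infty\}\cup\{p\le Z\}$, $\Q_S=\prod_{l\in S}\Q_l$ and $\Z_S=\Z[1/p:p\le Z]$. We write $w_S$ for the product of the $w_l$ with $l\in S$.

\subsection{Parametrisation}
Let $e_0=e_1\wedge e_2-e_3\wedge e_4$, so that $P(e_0)=-1$. Its stabiliser in $\mathrm{SL}_4$ is $G\cong\mathrm{Sp}_4$. The orthogonal complement $E$ of $e_0$, with the form $P$, is the sum of $\langle1\rangle$ and two hyperbolic planes, and $G$ is its spin group.

Let $\mathfrak o$ be $\Z_S$ or $\Q_l$. We consider pairs $(\iota,s)$, where $\iota:L_v\otimes\mathfrak o\to E(\mathfrak o)$ is linear with $P\circ\iota=Q_v$, and $s\in\mathfrak o^4$ is primitive. Over a field, primitive means nonzero. We call $\iota$ primitive if it is injective with torsion-free cokernel.

\begin{lem}\label{param}
There is a $G(\mathfrak o)$-invariant map $(\iota,s)\mapsto x(\iota,s)\in M_v\otimes\mathfrak o$, quadratic in $s$, with $F(x(\iota,s))=0$. Above each primitive zero $x$ lies exactly one orbit, and it is free.

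For $\mathfrak o=\Z_S$, the corresponding $\iota$ is primitive if and only if $x$ is nonsingular modulo all $p>Z$. If $v$ is good and $m\ge1$ has no prime factor $p\le Z$, the number of orbits above $mx$ is at most
$$\rho_v(m)=\tau(m)(mm_*)^{1/2},$$
where $m_*$ is the part of $m$ composed of primes with $p^2\mid\Delta(v)$.
\end{lem}
\begin{proof}
Extend $\iota$ to $M_v$ by sending $(0,1)$ to $e_0$. The group $\mathrm{SL}_4(\mathfrak o)$ is transitive on the vectors with $P=-1$ and on primitive vectors $s$. So our orbits correspond to the orbits of isometric maps $M_v\otimes\mathfrak o\to\wedge^2\mathfrak o^4$ under the stabiliser of $s=e_1$ in $\mathrm{SL}_4(\mathfrak o)$. Write such a map as
$$\sum_{i=1}^3\beta_i\,e_1\wedge e_{i+1}+\alpha_1e_3\wedge e_4+\alpha_2e_4\wedge e_2+\alpha_3e_2\wedge e_3,$$
with linear forms $\alpha_i,\beta_i$. It is isometric precisely when $F=\sum\alpha_i\beta_i$. Define $x$ by $\det(x,\cdot,\cdot,\cdot)=\alpha_1\wedge\alpha_2\wedge\alpha_3$. This is regular and homogeneous of degree two in $s$, and $F(x)=0$ since $\alpha(x)=0$.

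The stabiliser acts on $\alpha$ through $\mathrm{SL}_3(\mathfrak o)$, and its unipotent radical adds to $\beta$ an alternating matrix times $\alpha$. A primitive $x$ determines $\alpha$ up to $\mathrm{SL}_3(\mathfrak o)$. As $F(x)=0$, a suitable $\beta$ exists, and it is unique up to the radical. This gives one free orbit. Modulo $p$ the kernel of $\alpha$ is spanned by $x$, and $2F(x,\cdot)=\sum\beta_i(x)\alpha_i$. This gives the criterion for primitivity.

Above $mx$ the $\alpha_i$ span a submodule of index $m$ in the linear forms vanishing at $x$. Let $p^e\,\|\,m$. Since $F$ has rank at least three modulo $p$, it is not divisible by a linear form there. So over $\Z_p$ the submodule has a basis $t_1,t_2,p^et_3$, where $t_1,t_2,t_3$ are coordinates on $M_v/\Z x$. In this case $\beta$ is still unique up to the radical. The submodule is determined by the line $t_1=t_2=0$ modulo $p^e$, which lies on $F=0$ and passes through $x$.

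If $x$ is nonsingular modulo $p$, such lines are the projective zeros modulo $p^e$ of a binary quadratic form that is nonzero modulo $p$. There are at most $2p^{e/2}$ of these. If $x$ is singular, then $p^2\mid\Delta(v)$, and the lines give points modulo $p^e$ on a smooth conic. There are at most $2p^e$ of these.
\end{proof}

Since $m_*$ involves at most two primes, we have
\begin{align}\label{rho}
\sum_{m\le M}\rho_v(m)\ll M^{3/2+\eps}.
\end{align}
Let $\varrho_v(x)$ be the number of $G(\Z_S)$-orbits above $x$ with $\iota$ primitive, and put
$$\Sigma_v(B)=\sum_{x\in M_v\otimes\Z_S}\varrho_v(x)\,w_S(x/B).$$

Put $V=B^{1/2}$, and write $\tilde v=(v/V,(v)_{p\le Z})\in\Q_S^4$. Let $0\le\phi\le1$ be a continuous function on the vectors of $\Q_S^4$ that are primitive at all $p\le Z$. We choose it equal to one where (A2) and (A3) hold, and supported where they hold with $\vartheta/2$ in place of $\vartheta$. Its support is compact, and $\Delta$ vanishes there at no place. From now on, sums over $v$ run over good vectors. The aim of this section is the following result, and in its proof implied constants may depend on $Z$ and $\phi$.

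\begin{prop}\label{equi}
The limit $I_v=\lim_{t\to\infty}t^{-2}\Sigma_v(t)$ exists, and
$$\sum_v\phi(\tilde v)\Sigma_v(B)=B^2\sum_v\phi(\tilde v)I_v+o(B^3).$$
\end{prop}

We first write $\Sigma_v(B)$ as a period. Put $G_S=G(\Q_S)$ and $\Gamma=G(\Z_S)$. By Witt's theorem the isometric embeddings of $\tilde v\wedge\Q_S^4$ in $E(\Q_S)$ form finitely many $G_S$-orbits. Nearby nondegenerate forms are isometric by isometries depending continuously on the forms. After a partition of unity we may therefore assume that the orbits have representatives $j=j_{\tilde v}$ that are continuous on the support of $\phi$ and have image independent of $\tilde v$.

Let $\Pi$ be the orthogonal complement of the image of $j$, and let $T\subset G_S$ be the stabiliser of $j$, with a fixed Haar measure. Then $T$ is the spin group of the binary space $\Pi$. It is a one-dimensional torus, split exactly where $\Delta$ is a square, and it acts on the four-dimensional space with eigenvalues $t,t,t^{-1},t^{-1}$.

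The vector $x(j,\xi)$ vanishes exactly when the maximal isotropic space $\xi\wedge\Q_l^4$ meets the image of $M_v$ in a plane, or equivalently meets $\Pi$. This says that $\xi$ lies in an eigenplane of $T$. As $x(j,\cdot)$ is quadratic and $T$-invariant, we get at each place
\begin{align}\label{size}
|x(j,\xi)|\asymp|\xi_+||\xi_-|\ \text{ if $T$ is split},\qquad|x(j,\xi)|\asymp|\xi|^2\ \text{ otherwise},
\end{align}
where $\xi_\pm$ are the components in the eigenplanes. Here $x(j,\xi)$ is formed with the volume form attached to $\tilde v$. At the real place, replacing $\tilde v$ by $v$ multiplies it by $V^2=B$.

For each $\Gamma$-orbit of primitive embeddings $\iota$ over $\Z_S$ that lie in $G_Sj$, choose $g_\iota$ with $\iota=g_\iota j$. There are finitely many such orbits by the theorem of Borel and Harish-Chandra. Each $\Gamma g_\iota T$ is compact, since $\Delta(v)$ is not a square. Let $\mu_{v,j}$ be the sum of the measures on these orbits induced by the Haar measure of $T$.

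For a function $f$ on $\Q_S^4$ put $\widehat f(\Gamma g)=\sum_sf(g^{-1}s)$, the sum being over primitive $s\in\Z_S^4$. Unfolding gives
\begin{align}\label{unfold}
\int\widehat f\,d\mu_{v,j}=\sum_{(\iota,s)\bmod\Gamma}\int_Tf(t^{-1}g_\iota^{-1}s)\,dt .
\end{align}
The torus acts properly and freely on the set of $\xi$ for which no component of $x(j,\xi)$ is zero. Choose there a continuous cut-off function $b\ge0$ with $\int_Tb(t\xi)\,dt=1$, having compact support above compact subsets of the quotient. Put $f_{j,\tilde v}(\xi)=b(\xi)w_S(x(j,\xi))$. These functions are continuous in $(\tilde v,\xi)$ and have a common compact support. Lemma \ref{param} over the $\Q_l$ and \eqref{unfold} give
\begin{align}\label{period}
\Sigma_v(B)=\sum_j\int\widehat f_{j,\tilde v}\,d\mu_{v,j}.
\end{align}
We now fix $j$ and study the $T$-invariant measures
$$\mu_B=B^{-3}\sum_v\phi(\tilde v)\mu_{v,j}\qquad\text{on }\Gamma\backslash G_S.$$
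By (A2) we may assume that $\Delta$ is the square of a unit at two fixed odd primes $p_1,p_2\le Z$ throughout the support of $\phi$.

\subsection{Bounds for the Packets}
A point $\Gamma g$ defines the real lattice of vectors $g_\infty^{-1}s$, with $s\in\Z_S^4$ and $g_p^{-1}s\in\Z_p^4$ for all $p\le Z$. It is unimodular and symplectic. Let $\lambda(\Gamma g)\le2$ be its first minimum.

\begin{lem}\label{cusp}
For $0<r\le2$ we have $\mu_B(\lambda\le r)\ll r^4$.
\end{lem}
\begin{proof}
Apply \eqref{unfold} to the indicator function of $\{|\xi_\infty|\le r\}\times\prod\Z_p^4$. Each $x=x(\iota,s)$ that occurs is nonzero, since $Y_v$ contains no rational line. It satisfies $|x|\ll r^2B$ and $|x|_p\ll1$ for $p\le Z$. Write $x=m_Smx_0$, where $x_0\in\Z^7$ is primitive, $m_S$ is a positive $S$-unit with bounded denominator, and $m$ is a positive integer coprime to $S$. Put $M=r^2B/|x_0|\gg1$.

By \eqref{size} the integral over $T$ is $O(M^\eps)$. By Lemma \ref{param} and \eqref{rho}, each pair $(x_0,v)$ therefore contributes $O(M^{3/2+3\eps})$. By \eqref{pairs} there are $O(r^4B^3M^{-2})$ pairs in a dyadic range of $M$. Summing over these ranges proves the lemma.
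\end{proof}

Thus the $\mu_B$ have bounded mass and are tight. Let $\mu$ be a weak limit of them as $B\to\infty$. For $u\in E(\Q_{p_1})$ let $\psi(u)$ be the value of $P$ on the orthogonal projection of $u$ to $\Pi$.

\begin{lem}\label{thin}
Let $u\in E(\Q)$ be nonzero and let $\mathcal K\subset G_S$ be relatively compact. Uniformly in $t_0\in\Q_{p_1}$ and $e\ge1$,
$$\mu\bigl\{\Gamma g:\ g\in\mathcal K,\ |\psi(g_{p_1}^{-1}u)-t_0|_{p_1}\le p_1^{-e}\bigr\}\ll_{u,\mathcal K}p_1^{-e/2}.$$
\end{lem}
\begin{proof}
We may take $\mathcal K$ open, and then it suffices to bound the $\mu_B$-measure as $B\to\infty$. We majorise the indicator function of the set by a sum over $u'\in\Gamma u$ and unfold. This gives a sum over $\Gamma$-orbits of pairs $(\iota,u')$ that satisfy the condition on $\psi$. The weight of an orbit is at most the measure of the set of $t\in T$ with $t^{-1}g_\iota^{-1}u'\in\mathcal K^{-1}u$.

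To such a pair attach the linear form $c=P(u',\iota(\cdot))$ on $L_v$. After replacing $u$ by a fixed multiple, we may assume that $u\in E(\Z)$ and that $c$ is integral. So $c\in v^\perp$ and $|c|\ll V$. With $n=P(u)$, the Gram determinant of a basis of $\iota(L_v)$ together with $u'$ is $N=D(v,c)-n\Delta(v)$. The projection of $u'$ to $\iota(L_v)^\perp$ has norm $-N/\Delta(v)$. The condition on $\psi$ therefore reads
\begin{align}\label{cond}
|N/\Delta(v)+t_0|_{p_1}\le p_1^{-e}.
\end{align}

We claim that $N\ne0$ for large $B$. Otherwise the projection vanishes, because $\iota(L_v)^\perp$ is anisotropic over $\Q$. As $\iota$ is primitive, we then have $u'=\iota(z)$ with $z\in L_v\otimes\Z_S$ nonzero and bounded at all places of $S$. This contradicts $\lambda_1(L_v)\gg V^{0.66}$. It follows that the weight is
\begin{align}\label{Tvol}
\ll\prod_{l\in S}\bigl(1+\bigl|\log|N/\Delta(v)|_l\bigr|\bigr)\ll\log(2+V^4/|N|)\prod_{p\le Z}r_p^+ .
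\end{align}

Next we count the orbits belonging to a given $(v,c)$. By Witt's theorem they lie in one orbit of $\mathrm{SO}(E)(\Q)$, and the image of $\Gamma$ has finite index in $\mathrm{SO}(E)(\Z_S)$. So their number is $\ll\prod_{p>Z}n_p$, where $n_p$ is the number of self-dual lattices in $E(\Q_p)$ that contain $\Lambda=\iota(L_v\otimes\Z_p)+\Z_pu'$. Split off a maximal unimodular summand $\Lambda_0$ of $\Lambda$. Its rank is at least two, as $v$ is good.

If the rank is four, then $n_p=1$. If it is three, we count self-dual lattices in the binary space $\Lambda_0^\perp$ that contain a given vector. There are at most $1+\operatorname{ord}_pN$ of these, and none if the space is anisotropic and $\operatorname{ord}_pN$ is odd. For $p\nmid\Delta(v)$ the space is isotropic exactly when $\chi_v(p)=1$. So $n_p\le r_p$ in both cases.

If the rank is two, let $p^i$ be the content of the binary complement of $\Lambda_0$ in $\Lambda$. The bound of Venkov and Pall for binary lattices in a ternary space, see \cite[Appendix A]{ELMV2}, states that $n_p\ll(1+\operatorname{ord}_pN)^2p^{\lfloor i/2\rfloor}$ with an absolute constant. So again $n_p\le r_p$, unless $i\ge2$.

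If $i\ge2$, then $p^2\mid\Delta(v)$ and $p^{2i}\mid N$. Since $v$ is good and $|N|\ll V^4$, this happens for at most one $p$, and then $V^{0.99}\ll p\ll V$ and $i=2$. For given $v$ there are $O(V^{0.04})$ possible values of $N$. In a reduced basis the coordinates of $c$ are $O(V^{0.68})$, so each value occurs for $O(V^{0.68+\eps})$ vectors $c$, by the bound from \cite{BG} quoted above. These terms total $O(V^{4+0.04+0.68+1+\eps})=o(B^3)$.

To the remaining terms we apply Lemma \ref{sieve}, with $C=V$ and $k=p_1^e\prod_{p\le Z}p$, in dyadic ranges of $|N|$. The logarithm in \eqref{Tvol} is integrable. The set \eqref{cond} has measure $O(p_1^{-e})$, because $D(v,\cdot)$ is nondegenerate modulo $p_1$. The Cauchy--Schwarz inequality now gives the lemma.
\end{proof}

In particular $\mu$ gives measure zero to
$$\mathcal D=\{\Gamma g:\ \psi(g_{p_1}^{-1}u)=0\text{ for some nonzero }u\in E(\Q)\}.$$

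\subsection{Measure Rigidity}
For $i=1,2$ let $a_i\in T$ have eigenvalues $p_i,p_i,p_i^{-1},p_i^{-1}$ at the place $p_i$ and be trivial elsewhere. On $E(\Q_{p_1})$ the element $a_1$ fixes $\Pi^\perp$ pointwise and has eigenvalues $p_1^{\pm2}$ on two isotropic vectors $e_\pm$ spanning $\Pi$. The function $\psi(u)$ is a nonzero multiple of $P(u,e_+)P(u,e_-)$. The subgroup $\mathcal U\cong\Q_{p_1}^3$ contracted by $a_1$ is abelian, with Lie algebra $e_+\wedge\Pi^\perp$. The element $a_1$ acts on it by a scalar, and $a_2$ centralises it.

For leafwise measures and their basic properties we refer to \cite{EL2}. We need the following case of the low entropy theorem \cite[Theorem 1.4]{EL1}, which is also stated in \cite[Section 6]{EL3}.

\begin{thm}[Einsiedler--Lindenstrauss]\label{LE}
Let $\mu'$ be an $a_1$-invariant probability measure on $\Gamma\backslash G_S$. Suppose that almost everywhere the support of its leafwise measure along $\mathcal U$ spans a fixed subspace $\mathcal P\ne0$. Then at least one of the following holds.
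\begin{enumerate}
\item Every conull set contains two distinct points of one $\mathcal U$-orbit with the same leafwise measure.
\item For every $\eps>0$ and every neighbourhood $O$ of the identity in the centraliser of $\mathcal P$ in $G_S$, there is a set of measure greater than $1-\eps$ in which any two sufficiently close points with the same leafwise measure differ by an element of $O$.
\end{enumerate}
\end{thm}

\begin{lem}\label{haar}
The measure $\mu$ is a multiple of the Haar measure.
\end{lem}
\begin{proof}
\emph{Entropy.} For a small neighbourhood $O$ of the identity put $O_e=\bigcap_{|i|\le e}a_1^iOa_1^{-i}$. At $p_1$ its elements lie within $O(p_1^{-2e})$ of the centraliser of $a_1$, which preserves $\psi$. So Lemma \ref{thin} gives $\mu(\Gamma gO_e)\ll p_1^{-e}$ uniformly on compact sets.

As in \cite{ELMV1}, it follows that almost every $a_1$-ergodic component has positive entropy. Indeed, suppose not, and take a finite partition whose atoms have small diameter, apart from one of very small measure. By the Shannon--McMillan--Breiman theorem and the ergodic theorem, a set of measure $\gg1$ in the compact part is covered by $\exp(o(e))$ itineraries of length $2e+1$, each visiting the exceptional atom at most $\eps e$ times. Each such itinerary is covered by $\exp(O(\eps e))$ sets $\Gamma gO_e$, as only these visits require a subdivision. For small $\eps$ this contradicts the bound above.

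Let $\mu'$ be a typical ergodic component of $\mu$ for the group generated by $a_1$ and $a_2$. Then $\mu'(\mathcal D)=0$, and by positive entropy its leafwise measures along $\mathcal U$ are nontrivial. The span $\mathcal P$ of their support is invariant under $a_1$ and $a_2$, hence constant. So Theorem \ref{LE} applies.

\emph{The second alternative is impossible.} The leafwise measures are unchanged by $a_2$. Under the second alternative, Poincar\'e recurrence gives a point $\Gamma g\notin\mathcal D$ and a relation $\gamma ga_2^n=gh$, with $\gamma\in\Gamma$, $n\ge1$ and $h$ a small element centralising $\mathcal P$. At $p_2$ this shows that no eigenvalue of $\gamma$ is a $p_2$-adic unit. At $p_1$ it shows that $g_{p_1}^{-1}\gamma g_{p_1}$ commutes with a nonzero element $\mathsf n=e_+\wedge e'$ of the Lie algebra of $\mathcal U$.

If $P(e')=0$, then $\mathsf n$ has rank one on the four-dimensional space. Every symplectic matrix commuting with it has an eigenvalue $\pm1$, a contradiction. If $P(e')\ne0$, then $\mathsf n^2$ acts on $E$ as a nonzero multiple of $P(\cdot,e_+)e_+$. So $\gamma^2$ fixes $g_{p_1}e_+$. Since $\gamma^2\ne\pm1$, there is a nonzero $u\in(\gamma^2-1)E(\Q)$, and it is orthogonal to $g_{p_1}e_+$. Thus $\Gamma g\in\mathcal D$, again a contradiction.

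\emph{Unipotent invariance.} So the first alternative holds. By ergodicity, almost every leafwise measure is preserved up to a scalar by a nontrivial closed group of translations. The scalars are trivial, since each translation lies in a compact group. By recurrence under $a_1$ this group is a subspace, and by ergodicity it is constant. Hence $\mu'$ is invariant under a one-parameter subgroup $\mathcal U_1\subset\mathcal U$.

For $g\in G_S$ let $\mathbf H_g$ be the smallest $\Q$-subgroup of $G$ containing $g_{p_1}\mathcal U_1g_{p_1}^{-1}$. We claim that $\mathbf H_g=G$ almost everywhere. Otherwise it equals a fixed proper subgroup $\mathbf H$ on a set of positive measure. The identity component of the normaliser of $\mathbf H$ is then a proper subgroup, and it acts reducibly on $E(\Q)$. For if not, it is absolutely irreducible, since five is prime and the group contains a nontrivial unipotent element. The only proper connected irreducible subgroup of $\mathrm{SO}_5$ is the principal $\mathrm{PGL}_2$. Its nontrivial unipotent elements have a single Jordan block, whereas $(h-1)^3=0$ on $E$ for $h\in\mathcal U$.

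So the rational points of the normaliser permute a finite set of nonzero proper subspaces of $E(\Q)$. Let $J$ be one of them. By recurrence there is a $g$ with $\Gamma g\notin\mathcal D$ and a sequence $g_i=\gamma_iga_1^{n_i}\to g$, with $\gamma_i\in\Gamma$, $n_i\to\infty$ and $\mathbf H_{g_i}=\mathbf H_g=\mathbf H$. Each $\gamma_i$ normalises $\mathbf H$, so we may assume that $\gamma_iJ=J'$ is constant. At $p_1$ we then have
$$a_1^{-n_i}g^{-1}J=g_i^{-1}J'\longrightarrow g^{-1}J'.$$
Hence $g^{-1}J'$ is $a_1$-invariant. If it contains $\Pi$, then $\psi$ vanishes on its orthogonal complement. If not, it omits $e_+$ or $e_-$, and $\psi$ vanishes on the space itself. Either way $\Gamma g\in\mathcal D$, and the claim follows.

We finally use the theorem of Ratner \cite{Ra} and Margulis and Tomanov \cite{MT}, in the arithmetic form of \cite[Theorem 2]{To}. It states that every $\mathcal U_1$-ergodic probability measure is the invariant measure on an orbit $\Gamma H'g$. Here $H'$ has finite index in $\mathbf H'(\Q_S)$ for a $\Q$-subgroup $\mathbf H'$, and $g\mathcal U_1g^{-1}\subset H'$. By the claim $\mathbf H'=G$ for almost every component of $\mu'$. As $G_S$ has no proper subgroup of finite index, $\mu'$ is the Haar measure.
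\end{proof}

\begin{proof}[Proof of Proposition \ref{equi}]
Let $f$ be continuous with compact support. By Siegel's formula the Haar mean of $\widehat f$ is $I(f)=\prod_{p>Z}(1-p^{-4})\int f$. A unimodular symplectic lattice of rank four has $\lambda_3\gg1$, so $\widehat f\ll\lambda^{-2}$. By Lemma \ref{cusp}, $\widehat f$ is uniformly integrable for the $\mu_B$. Lemma \ref{haar} therefore gives
$$\int\widehat f\,d\mu_B=\|\mu_B\|I(f)+o(1),$$
where $\|\cdot\|$ is the total mass. The same holds for every piece of a finer partition of unity. Since $f_{j,\tilde v}$ is continuous in $\tilde v$, we deduce from \eqref{period} that
$$\sum_v\phi(\tilde v)\Sigma_v(B)=\sum_v\phi(\tilde v)\sum_j\|\mu_{v,j}\|I(f_{j,\tilde v})+o(B^3).$$

Now fix $v$ and $B$. Dilating $f_{j,\tilde v}$ by $t^{1/2}$ at the real place turns the left side of \eqref{period} into $\Sigma_v(tB)$. As $t\to\infty$, lattice point counting shows that the Siegel transform of the dilate is $t^2(I(f_{j,\tilde v})+o(1))$, uniformly on the compact support of $\mu_{v,j}$. So $I_v$ exists, and $B^2I_v=\sum_j\|\mu_{v,j}\|I(f_{j,\tilde v})$.
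\end{proof}

\section{Additional Results}\label{add}
In this section the constants in the $O$-terms do not depend on $Z$ or $\vartheta$. For good $v$ let $\Upsilon_v(B)$ be the sum of $w(x/B)$ over those $x\in Y_v$ that are nonsingular on $Y_v$ modulo every $p>Z$. For $l\in S$ let $\sigma_l(v)$ be the integral of $w_l$ over the zeros of $F$ in $M_v\otimes\Q_l$, for the measure $dx/dF$ given by a basis of $M_v$. The function $\sigma_\infty$ is homogeneous of degree $-2$. For $p>Z$ let $\sigma_p(v)$ be the density of the zeros that are nonsingular modulo $p$. Counting points on a smooth quadric or a cone over $\mathbb F_p$ gives
\begin{align}\label{sigmap}
\sigma_p(v)=1+\chi_v(p)p^{-1}+O(p^{-2})\qquad(p>Z).
\end{align}
Put $\sigma(v)=\prod_l\sigma_l(v)$, with the primes taken in increasing order.

\begin{lem}\label{mass}
We have $I_v=(1+O(Z^{-1/3}))\sigma(v)$ and
$$\sum_v\phi(\tilde v)|\Sigma_v(B)-\Upsilon_v(B)|\ll Z^{-1/3}R^2B^3.$$
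\end{lem}
\begin{proof}
By Lemma \ref{param},
\begin{align}\label{diff}
0\le\Sigma_v(B)-\Upsilon_v(B)\le\sum_{m>Z}\rho_v(m)\sum_{x\in Y_v}w\bigl(x/(B/m)\bigr),
\end{align}
where $m$ has no prime factor $p\le Z$. Summed over $v$, the range $m\asymp M$ contributes $O(R^2B^3M^{-1/2+\eps})$, by \eqref{rho} and \eqref{pairs}. This proves the second claim.

For the first we fix $v$. If $Y_v$ is not everywhere locally soluble, both sides vanish. Otherwise it is a flag variety of Picard rank one with a rational point. For these the Manin--Peyre conjecture and equidistribution are known \cite{FMT,Pe}, so $\Upsilon_v(t)=t^2(\sigma(v)+o(1))$ as $t\to\infty$. If the points that are singular modulo some $p>Z$ are included, at most two local densities change, each by $O(1/p)$. Dividing \eqref{diff} by $B^2$ and letting $B\to\infty$ therefore gives
$$0\le I_v-\sigma(v)\ll\sigma(v)\sum_{m>Z}\rho_v(m)m^{-2}\ll Z^{-1/3}\sigma(v).\qedhere$$
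\end{proof}

\begin{lem}\label{average}
We have
$$B^2\sum_v\phi(\tilde v)\sigma(v)=B^3\bigl(1+O(Z^{-1/4})\bigr)\int_{\Q_S^4}\phi\prod_{l\in S}\sigma_l\,dv+o(B^3).$$
\end{lem}
\begin{proof}
By \eqref{sigmap} and (R1), good vectors in the support of $\phi$ satisfy
$$\prod_{p>Z}\sigma_p(v)=\bigl(1+O(Z^{-1})+o(1)\bigr)\mathcal L(v),\qquad\mathcal L(v)=\prod_{Z<p\le(\log B)^{100}}\bigl(1+\chi_v(p)/p\bigr).$$
Let $v$ run over all integral vectors in a fixed box dilated by $B^{1/2}$ and in a fixed class to a modulus composed of primes $p\le Z$. Expand $\mathcal L$ and $\mathcal L^2$ as sums over squarefree moduli. By Rankin's trick the moduli above $B^{1/10}$ contribute $o(1)$, and to the others $v$ is equidistributed. So both means are
$$\prod_{p>Z}\bigl(1+O(p^{-3/2})\bigr)+o(1).$$
Hence the mean of $|\mathcal L-1|$ is $O(Z^{-1/4})+o(1)$. By Lemma \ref{reg} and its proof, the good vectors have relative density $1+O(Z^{-1})+o(1)$. Since $\phi\prod_{l\in S}\sigma_l$ is continuous with compact support and $\sigma_\infty(v)=B^{-1}\sigma_\infty(v/V)$, the lemma follows from Riemann sums.
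\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}
It remains to prove \eqref{weighted}. Let $w'$ be the weight obtained from $w$ by multiplying $w_\infty(x)$ by $|z|$. We apply the previous two sections to $w'$ and evaluate in two ways the sum
$$\mathcal M=\sum_{[x]\in X^\circ}w'(x/B)\,\#\{v\in U_x\text{ primitive}:|v|\le RB^{1/2}\}.$$

\subsection{Summation over $v$}
If $x$ is $\eta$-balanced, the number of $v$ is $\pi R^2B(\zeta(2)|z|)^{-1}(1+O_\eta(R^{-1/2}))$. For every $x$ it is $O(R^2)$. So Proposition \ref{exc}(a) gives
\begin{align}\label{first}
\mathcal M=\frac{\pi R^2}{\zeta(2)}\Bigl(\Upsilon(B)+O(\eta^2B^3)+O_\eta(R^{-1/2}B^3)+o(B^3)\Bigr).
\end{align}

\subsection{Summation over $x$}
We compare $\mathcal M$ with $\sum_v\phi(\tilde v)\Upsilon_v(B)$. In the latter sum the planes contribute $o(B^3)$. To see this, note that a plane not defined over $\Q$ has $O(B^2)$ points. A rational plane projects onto a plane of the Grassmannian, given by $v_0\in U_x$ or by $c_0\in U_x^\perp$ for a fixed vector. In the first case a primitive $v\in U_x$ other than $\pm v_0$ has $|v|\gg B$. In the second case $Y_v$ contains a rational line, so $v$ is irregular.

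Every admissible pair with $[x]\in X^\circ$ has the same weight in both sums. By Proposition \ref{exc} we get
$$\mathcal M=\sum_v\phi(\tilde v)\Upsilon_v(B)+O(\eta^2R^2B^3+\mathcal E)+o(B^3).$$
Proposition \ref{equi} and Lemmas \ref{mass} and \ref{average} now give
\begin{align}\label{second}
\frac{\mathcal M}{B^3}=\bigl(1+O(Z^{-1/4})\bigr)\int\phi\prod_{l\in S}\sigma_l\,dv+O\bigl(R^2Z^{-1/3}+\eta^2R^2+B^{-3}\mathcal E\bigr)+o(1).
\end{align}

\subsection{Local Densities and Conclusion}
Consider the variety of pairs $(v,z)$ with $v,z\ne0$ and $v\wedge z=0$. It carries two volume forms. One is $dv$ times the volume form of $v\wedge\Q^4$, and the other is $dz/dP$ times the area form that $z$ induces on its plane. Both are invariant under the transitive action of $\mathrm{SL}_4$, and they agree up to sign at $(e_1,e_1\wedge e_2)$. Fubini's theorem therefore gives
$$\int_{|v|\le R}\sigma_\infty\,dv=\pi R^2\int\frac{w_\infty'}{|z|}\,d\omega_\infty=\pi R^2\int w_\infty\,d\omega_\infty,\qquad\int_{v\text{ primitive}}\sigma_p\,dv=(1-p^{-2})\int w_p\,d\omega_p .$$

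As $\vartheta\to0$, the integral in \eqref{second} tends to the integral over the vectors with $|v|\le R$ that satisfy (A2). For large $p\le Z$ the set $\chi_v(p)=1$ has relative mass $\frac12+O(p^{-1/2})$ for the measure $\sigma_p\,dv$. So the effect of (A2) disappears as $Z\to\infty$. We let $B\to\infty$, then $\vartheta\to0$, and then $Z\to\infty$ in \eqref{second}, using Proposition \ref{exc}(b). This yields
$$\limsup_{B\to\infty}\Bigl|\frac{\mathcal M}{B^3}-\frac{\pi R^2}{\zeta(2)}\prod_l\int w_l\,d\omega_l\Bigr|\ll\eta^2R^2 .$$
Together with \eqref{first} it gives
$$\limsup_{B\to\infty}\Bigl|\frac{\Upsilon(B)}{B^3}-\prod_l\int w_l\,d\omega_l\Bigr|=O(\eta^2)+O_\eta(R^{-1/2}).$$
Letting $R\to\infty$ and then $\eta\to0$ we obtain \eqref{weighted}, and with it Theorem \ref{main}. \qed

\end{document}
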